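\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage[margin=1.05in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{alphateo}{Theorem}
\renewcommand{\thealphateo}{\Alph{alphateo}}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\PMod}{\operatorname{PMod}}
\newcommand{\wn}{\operatorname{wn}}
\newcommand{\po}{\pi_1^{orb}}

\title{The commensurability conjecture\\ for strata of translation surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Kontsevich and Zorich conjectured that the orbifold fundamental group of each connected component of a stratum of translation surfaces is commensurable with a mapping class group. We prove that this holds if and only if the component is hyperelliptic. The main obstruction is an infinitely generated centralizer. We find one for every non-hyperelliptic component except $\cH^{odd}(4)$, $\cH(3,1)$ and $\cH^{even}(6)$, and so we also classify the components whose groups are virtually semihyperbolic. Finally, we show that no framed mapping class group of genus at least $2$ is of type $FP_\infty$.
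\end{abstract}

\section*{Introduction}

In 1997 Kontsevich and Zorich predicted that strata of translation surfaces behave like moduli spaces of Riemann surfaces. Every connected component should be an orbifold classifying space, and its orbifold fundamental group should be commensurable with some mapping class group \cite{KZ97}.

In this article we decide the second prediction for every component in every genus. We also determine exactly which components are governed by spherical-type Artin groups.

\textbf{Strata and their monodromy.} The stratum $\cH(k_1,\dots,k_n)$ parametrizes closed Riemann surfaces of genus $g\geq2$ with a holomorphic $1$-form whose zeros have orders $k_1,\dots,k_n\geq 1$. Its components were classified in \cite{KZ03}. The strata $\cH(2g-2)$ and $\cH(g-1,g-1)$ each have one hyperelliptic component, and there are no other components in genus $2$. A stratum of genus $g\geq3$ has exactly one non-hyperelliptic component, unless $g\geq4$ and all the $k_i$ are even. In that case it has two, distinguished by the parity of a spin structure.

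Let $\Mod_{h,p}^b$ be the mapping class group of the compact connected oriented surface of genus $h$ with $p$ marked points and $b$ boundary components. We omit $b$ when it is zero. A component $\cC$ has a topological monodromy map
$$\rho_\cC:\po(\cC)\to\Mod_{g,n}.$$
This map factors through $\po(\PP\cC)$, where $\PP\cC=\cC/\CC^*$.

\textbf{The commensurability problem.} Two groups are \textit{commensurable} if they have isomorphic finite-index subgroups. The hyperelliptic components satisfy the conjecture, since they give rise to braid groups. Looijenga--Mondello related $\cH^{odd}(4)$ and $\cH(3,1)$ to the Artin groups of types $E_6$ and $E_7$. They could not identify these with mapping class groups, and they suspected that the group of $\cH(1,1,1,1)$ is not commensurable with a central extension of the punctured genus $3$ mapping class group \cite{LM}. Giannini showed that $\ker\rho_\cC$ contains a non-abelian free group for $\cH^{odd}(4)$ and $\cH(3,1)$ \cite{Gi1}, and also for $\cH^{even}(6)$, which has type $E_8$ \cite{Gi2}. This rules out the obvious candidate for a commensuration, but no other.

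Salter proved that the monodromy of $\PP\cC$ is injective when there are sufficiently many simple zeros \cite{Sa}. Using this, Chen--Huang--Qiu--Yu recently showed that the group of the principal stratum $\PP\cH(1,\dots,1)$ is not of type $FP_{2g-2}$ for $g\geq7$. In particular, it is not commensurable with a mapping class group \cite[Theorem 1.2]{CHQY}. They also disproved the asphericity prediction for several families of components. Our first result completes the picture for commensurability.

\begin{alphateo}\label{A}
Let $\cC$ be a connected component of a stratum, and let $G$ be either $\po(\cC)$ or $\po(\PP\cC)$. The following are equivalent:
\begin{enumerate}
\item $\cC$ is hyperelliptic;
\item $G$ is commensurable with $\Mod_{h,p}^b$ for some $h,p,b\geq0$;
\item $G$ is commensurable with a central extension of a finite-index subgroup of some $\Mod_{h,p}$;
\item $\po(\PP\cC)$ is quasi-isometric to some $\Mod_{h,p}$.
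\end{enumerate}
\end{alphateo}

The same statement holds for quadratic differentials in genus at least $5$; see Theorem \ref{quad}.

\textbf{Artin groups and non-positive curvature.} We say that $\cC$ is \textit{of Artin type} if it is hyperelliptic or one of $\cH^{odd}(4)$, $\cH(3,1)$ and $\cH^{even}(6)$. One might hope that the other components at least have non-positively curved groups. A broad notion of non-positive curvature is semihyperbolicity \cite{AB}. It includes $\operatorname{CAT}(0)$ groups, biautomatic groups, mapping class groups \cite{DMS} and all hierarchically hyperbolic groups \cite{HHP}.

\begin{alphateo}\label{B}
For a connected component $\cC$ of a stratum, the following are equivalent:
\begin{enumerate}
\item $\cC$ is of Artin type;
\item $\po(\cC)$ is commensurable with a spherical-type Artin group;
\item $\po(\cC)$ is commensurable with a semihyperbolic group;
\item $\po(\cC)$ has a finite-index subgroup in which every element has a finitely generated centralizer.
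\end{enumerate}
\end{alphateo}

\textbf{Centralizers.} To treat all components at once, we need an obstruction that requires no knowledge of $\ker\rho_\cC$. The next theorem applies to every group between $\po(\cC)$ and its monodromy image.

\begin{alphateo}\label{C}
Suppose that $\cC$ is not of Artin type. Let $G_0$ be a finite-index subgroup of $\po(\cC)$, and let $Q$ be the quotient of $G_0$ by a normal subgroup contained in $\ker\rho_\cC$. Then the centralizer of some element of $Q$ has a finite-index subgroup that surjects onto a free group of infinite rank. In particular, this centralizer is not finitely generated.
\end{alphateo}

The element has as its monodromy a multitwist that cuts off a four-holed sphere $R$. Its centralizer therefore virtually maps to the free group $\PMod(R)$ of rank $2$. Winding numbers confine the image to the kernel $N$ of a surjection $\PMod(R)\to\ZZ$. The main work is to lift $N$ to elements that commute with the given one already in $\po(\cC)$. We do this inside two explicit families of translation surfaces, of genus $3$ and $4$, whose bases have computable fundamental groups.

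\textbf{Framed mapping class groups.} A \textit{framed mapping class group} is the stabilizer in $\Mod_{h,p}$, with $p\geq1$, of the homotopy class of a nowhere vanishing vector field on the punctured surface. Calderon--Salter proved that the monodromy groups of non-hyperelliptic components have this form for $g\geq5$ \cite{CS}. The conjecture is sometimes read with these groups in place of ordinary mapping class groups \cite{CR,Sa}. Our last result extends the failure of finiteness found in \cite{CHQY} from the principal stratum to all framings, by a different argument.

\begin{alphateo}\label{D}
For $h\geq2$ and $p\geq1$, no framed mapping class group in $\Mod_{h,p}$ is of type $FP_{3h-3+p}$.
\end{alphateo}

The group of an aspherical component is of type $FP_\infty$. Hence no component is both aspherical and has a group commensurable with one of these framed groups. In particular, the framed reading does not rescue the conjecture for the three components of type $E$.

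\textbf{Origin of the methods.} Proposition \ref{fibre} is an analogue, for a nodal curve of genus one, of the results of Shimada \cite{Sh} and Salter \cite{Sa} on fibres of Abel--Jacobi maps. Its proof is in the spirit of the Morse theory of \cite{BB,DPS}. The idea of entering $\cH^{odd}(2,2)$ through canonical covers of genus one differentials comes from \cite{CHQY}, where such covers are combined with Smith theory. Lemma \ref{Etype} uses both a theorem and the commensurator method of Cumplido--Paris \cite{CP}. The proof of Theorem \ref{D} adapts the geometric cycles of Millson--Raghunathan \cite{MR} to Teichm\"uller space.

\textbf{Structure of the paper.} Section 1 collects the facts that we need about strata. In Section 2 we compute the fundamental groups of two spaces of configurations, and in Section 3 we build families of translation surfaces over them. Theorems \ref{B} and \ref{C} are proved in Section 4, Theorem \ref{A} in Section 5 and Theorem \ref{D} in Section 6.

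\section{Winding numbers, surgeries and Artin groups}

\textbf{Winding numbers.} Fix a nowhere vanishing vector field on a punctured oriented surface. Every oriented simple closed curve $\beta$ then has a winding number $\wn(\beta)\in\ZZ$, and these numbers determine the homotopy class of the field. With suitable sign conventions, a Dehn twist acts by
\begin{equation}\label{twist}
\wn(T_\alpha\beta)=\wn(\beta)+\langle\beta,\alpha\rangle\wn(\alpha),
\end{equation}
where $\langle\cdot,\cdot\rangle$ is the algebraic intersection number \cite{HJ}. On a translation surface we use the horizontal vector field on the complement of the zeros. This field varies continuously in families, so the image of $\rho_\cC$ preserves all winding numbers.

\textbf{Flat forms.} A \textit{flat form} on a closed oriented surface is a smooth closed complex-valued $1$-form $\omega$ with two properties. It satisfies $i\,\omega\wedge\overline\omega>0$ outside a finite set, and near each point of that set it is holomorphic in some positively oriented complex coordinate. Local primitives of $\omega$ define a translation structure.

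A smooth family of flat forms on the fibres of a surface bundle, with zeros of constant orders, defines a map from the base to a stratum. The monodromy of this map is that of the bundle. Positivity is an open condition on compact sets, so flat forms can be glued with cut-off functions.

\textbf{Local surgeries.} Near a zero of order $m$ there is a coordinate $u$ with $\omega=d(u^{m+1})$. Let $P$ be a compact Riemann surface with one boundary component and a holomorphic form. Suppose that this form equals $d(v^{m+1})$ on a collar $\{1\leq|v|\leq2\}$ of the boundary $\{|v|=2\}$. For small $\lambda\in\CC^*$ we can remove the disk $\{|u|<|\lambda|\}$, multiply the form on $P$ by $\lambda^{m+1}$, and attach $P$ by $u=\lambda v$. We call this a \textit{local surgery}.

The following operations, and their compositions, are local surgeries \cite[Section 4.2]{KZ03}.
\begin{itemize}
\item \textit{Breaking up a zero} replaces a zero of order $m$ by zeros of any prescribed positive orders with sum $m$. If all orders are even, the parity is unchanged.
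\item \textit{Bubbling a handle} raises the genus by $1$ and the order of the zero by $2$. If all orders are even, either parity can be obtained.
\end{itemize}

\textbf{Components of Artin type.} Let $A(\Gamma)$ be the Artin group of a Dynkin diagram $\Gamma$, and let $A(\Gamma)_\Delta$ be its quotient by the center. We attach the diagrams $A_{2g}$, $A_{2g+1}$, $E_6$, $E_7$, $E_8$ to the components $\cH^{hyp}(2g-2)$, $\cH^{hyp}(g-1,g-1)$, $\cH^{odd}(4)$, $\cH(3,1)$, $\cH^{even}(6)$, respectively.

\begin{theorem}[\cite{LM,Gi2}]\label{artin}
If $\cC$ is of Artin type with diagram $\Gamma$, then $\PP\cC$ has a finite orbifold cover by the projectivized complement of the reflection arrangement of type $\Gamma$. In particular, $\po(\PP\cC)$ is commensurable with $A(\Gamma)_\Delta$.
\end{theorem}

This cover is Zariski open in an affine space, so all algebraic $\CC^*$-bundles on it are trivial. Therefore $\po(\cC)$ and $A(\Gamma)$ are both commensurable with $\ZZ\times A(\Gamma)_\Delta$.

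Spherical-type Artin groups are biautomatic \cite{Ch}, hence semihyperbolic. In a semihyperbolic group every element has a finitely generated centralizer \cite{AB}, and this last property passes to finite-index subgroups.

\section{Configurations with a prescribed product}

From here to the end of Section 4, we let $k\in\{3,4\}$ and $c=(-1)^k$. Define
$$Y=\{x\in(\CC\setminus\{0,1\})^k\mid x_i\neq x_j\text{ for }i\neq j\},\qquad \mu(x)=x_1\cdots x_k,\qquad X=\mu^{-1}(c)\subset Y.$$
Let $K$ be the kernel of the surjection $\mu_*:\pi_1(Y)\to\pi_1(\CC^*)=\ZZ$.

\begin{proposition}\label{fibre}
The space $X$ is connected, and its inclusion in $Y$ induces an isomorphism $\pi_1(X)\cong K$.
\end{proposition}

\begin{proof}
The connected cover of $Y$ with fundamental group $K$ is
$$\widetilde Y=\{(x,\zeta)\in Y\times\CC\mid\mu(x)=ce^\zeta\},$$
and $X$ is its subset $\{\zeta=0\}$. Let $B\subset\widetilde Y$ consist of the pairs $(x,\zeta)$ for which there are real numbers $r_i\geq0$ with
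$$r_1+\dots+r_k\leq1\qquad\text{and}\qquad x_i=e^{r_i\zeta}\quad\text{for all }i.$$
The set $B$ is closed and disjoint from $X$.

We first show that $B$ has real codimension at least $3$. Its parameters satisfy $c\,e^{(1-\sum r_i)\zeta}=1$. If $\sum r_i<1$, this equation gives $\zeta$ as one of countably many smooth functions of $r$, so this part of $B$ has dimension at most $k$. The case $\sum r_i=1$ requires $c=1$, hence $k=4$, and contributes dimension at most $3+2=5$. Thus $B$ is covered by countably many smooth images of manifolds of dimension at most $2k-3$, while $\widetilde Y$ has dimension $2k$. By transversality, paths and disks in $\widetilde Y$ with boundary in $X$ can be pushed off $B$ relative to their boundary.

Next, given $(x,\zeta)\in\widetilde Y$, consider the differential equation
$$\dot x_i=-\zeta\,x_i\,\frac{|x_i-1|^2}{\sum_j|x_j-1|^2},\qquad i=1,\dots,k,$$
on $(\CC^*)^k\setminus\{(1,\dots,1)\}$, with initial value $x$. The vector field is smooth and tangent to the hypersurfaces $\{x_i=x_j\}$ and $\{x_i=1\}$. So the solution stays in $Y$ for as long as it exists. It has the form
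$$x_i(t)=x_i\,e^{-r_i(t)\zeta},$$
where the functions $r_i\geq 0$ are non-decreasing and $\sum r_i(t)=t$. If the solution ceases to exist at a time $t_0\leq1$, it has a limit in $(\CC^*)^k$ at that time. The limit must be $(1,\dots,1)$, and then $(x,\zeta)\in B$.

Therefore the formula $t\mapsto(x(t),(1-t)\zeta)$ defines a homotopy, fixed on $X$, from the inclusion $\widetilde Y\setminus B\to\widetilde Y$ to a map into $X$. It follows that every path or disk in $\widetilde Y$ with boundary in $X$ is homotopic into $X$ relative to its boundary. This proves both assertions.
\end{proof}

Fix a base point $x^0\in X$ very close to $(-1,\dots,-1)$. Its coordinates lie in the interior of the disk $D=\{|z+1|\leq1/4\}$. Put $d(y)=\min\{1,|y|,|y-1|\}$, and consider the map
\begin{equation}\label{cable}
(\CC\setminus\{0,1\})\times S^1\to Y,\qquad (y,\lambda)\mapsto\big(y+\lambda\,d(y)(x_i^0+1)\big)_{i=1}^k.
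\end{equation}
It moves the disk $D$ around the plane by similarities, and it sends $(-1,1)$ to $x^0$. Let $b_0\in\pi_1(Y)$ be the image of the generator of $\pi_1(S^1)$. This is the full twist in $D$. For $\alpha\in\pi_1(\CC\setminus\{0,1\},-1)$, let $b_\alpha\in\pi_1(Y)$ be the image of $\alpha$.

Let $N$ be the subgroup of $\pi_1(\CC\setminus\{0,1\})$ formed by the loops with index zero about the origin. It is free of infinite rank. We have $\mu_*(b_0)=0$, and $\mu_*(b_\alpha)$ is $k$ times the index of $\alpha$ about the origin. Proposition \ref{fibre} now gives the following.

\begin{lemma}\label{commute}
The elements $b_0$ and $b_\alpha$, for $\alpha\in N$, belong to $\pi_1(X)$, and $b_0$ commutes with every such $b_\alpha$ in $\pi_1(X)$.
\end{lemma}

\section{Two families of translation surfaces}

In this section we construct a family of surfaces in $\cH(6)$ for $k=3$ and a family in $\cH(2,2)$ for $k=4$, and we describe their monodromy. Since $X$ is a smooth affine variety, it deformation retracts onto a compact submanifold with boundary $X_0$ containing $x^0$. All small constants below are chosen uniformly over $X_0$.

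\subsection{Meromorphic differentials}

For $x\in Y$ define
$$f_x(z)=\prod_{i=1}^k\frac{(1-x_i)(z-1)}{z-x_i}.$$
Then $f_x(z)=(z-1)^k(1+O(z-1))$ near $z=1$. For $x\in X$ we have $f_x(\infty)=c\,f_x(0)$.

If $k=3$, let $C_x$ be the Riemann sphere and let $\eta_x=f_x^2\,dz/z$. This form has a zero of order $6$ at $1$, double poles at the $x_i$, and simple poles at $0$ and $\infty$.

If $k=4$, let $C_x$ be the compact curve of genus one given by $w^2=f_x(z)$, and let $\eta_x=w\,dz/z$. This form is regular and non-zero at the four ramification points. It has simple poles at the four points over $0$ and $\infty$. It has double zeros at the two points over $1$, near which $w=\pm(z-1)^2(1+O(z-1))$. The sign labels these two points continuously over all of $Y$.

In both cases we call the zeros and poles of $\eta_x$ the \textit{special points} of $C_x$.

\subsection{Closing up the simple poles}

Let $x\in X_0$. Near a simple pole write $\eta_x=\varrho\,dz/z+d\phi$, where $\varrho\neq0$ and $\phi$ is holomorphic and vanishes at the pole. Since $f_x(\infty)=c\,f_x(0)$, each pole over $0$ has the same coefficient $\varrho$ as exactly one pole over $\infty$.

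Fix a smooth function $\chi$ equal to $0$ near $[0,1]$ and to $1$ near $[2,\infty)$, and let $r>0$ be small. Over $0$ we replace $\phi$ by $\chi(|z|/r)\phi$. This changes the form by $O(1)|dz|$ on $\{|z|\leq2r\}$. The change is small compared with $\varrho\,dz/z$, so positivity is preserved. We do the same over $\infty$ in the coordinate $1/z$.

Now discard the regions $\{|z|<r/2\}$ and $\{|z|>2/r\}$. For each matched pair of poles, identify the annulus $\{r/2\leq|z|\leq r\}$ with the annulus $\{1/r\leq|z|\leq2/r\}$ by
$$z\mapsto 2r^{-2}e^{i\theta_1}z.$$
The modified form descends to the quotient. For $k=4$ we obtain a family of flat forms in $\cH(2,2)$, parametrized by $(x,\theta_1)\in X_0\times S^1$. For $k=3$ we obtain tori that still have three double poles.

\subsection{Closing up the double poles}

Let $k=3$. Near $x_i$ there is a unique coordinate $v_i=a_i(x)/(z-x_i)$ such that
$$\eta_x=dv_i+s_i\,\frac{dv_i}{v_i}+d\psi_i,$$
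where $s_i\in\CC$ and $\psi_i=O(1/v_i)$ is holomorphic. The residues of $\eta_x$ at $0$ and $\infty$ cancel, so $s_1+s_2+s_3=0$.

Fix a flat torus $(M,\omega_M)$ with three disjoint coordinate disks $\{|u_i|\leq2\}$ on which $\omega_M=du_i$. Because $\sum s_i=0$, there is a smooth closed form $\xi_x$ on the complement of the three centers that equals $s_i\,du_i/u_i$ on the $i$-th disk. We choose it to depend linearly on $(s_1,s_2,s_3)$.

For small $\varepsilon>0$, remove the disks $\{|u_i|<1\}$ from $M$ and the disks $\{|v_i|>2/\varepsilon\}$ from the torus of the previous subsection. Glue the two surfaces by $u_i=\varepsilon v_i$. Use the form $\omega_M+\varepsilon\xi_x$ on $M$, and $\varepsilon$ times the modified form on the other torus. On the overlaps $\{1\leq|u_i|\leq2\}$ use
$$du_i+\varepsilon s_i\,\frac{du_i}{u_i}+\varepsilon\, d\big((1-\chi(|u_i|))\psi_i\big).$$
These forms fit together to a closed form. On the part coming from $M$, including the overlaps, it tends uniformly to $\omega_M$ as $\varepsilon\to0$. Hence for small $\varepsilon$ it is a flat form. The surface has genus $4$, and we obtain a family in $\cH(6)$ over $X_0\times S^1$.

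\subsection{Surgeries and monodromy}

Near each zero, of order $m=6$ or $m=2$, our flat forms equal $a(z-1)^m(1+O(z-1))\,dz$ with $a\neq0$ independent of the parameters. So the coordinate $u$ with $\omega=d(u^{m+1})$ can be chosen smoothly over the whole base. We may therefore perform any fixed local surgeries at the zeros throughout the family, with parameter $\lambda=\varepsilon'e^{i\theta_2}$. Trivial surgeries are allowed.

We call the resulting family over $X_0\times S^1\times S^1$ a \textit{model family}. If it lies in the component $\cC$, it induces a homomorphism
$$j:\pi_1(X)\times\ZZ^2\to\po(\cC).$$

Let $\Sigma$ be the fibre over $(x^0,0,0)$. If $k=4$, the cover $C_{x^0}$ splits into two sheets over the complement of $D$. On either sheet the ratio $w(0)/w(\infty)$ equals $\pm1$. It equals $1$, because $w$ is close to a constant multiple of $(z-1)^2/(z+1)^2$ there. Thus each sheet is glued to itself when we close up the simple poles. We fix one of the two sheets.

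In both cases $\Sigma$ contains a two-holed torus $E$, obtained from the complement of $D$ by gluing the end at $0$ to the end at $\infty$ and removing a small disk about $1$. We name three curves:
\begin{itemize}
\item $\delta$ is the boundary component $\partial D$ of $E$;
\item $\delta_1$ is the boundary component of $E$ around the point $1$;
\item $\gamma\subset E$ is the core of the gluing annulus.
\end{itemize}
The curves $\gamma$ and $\delta$ are essential in $\Sigma$. The curve $\delta_1$ is either essential or encircles a single marked point. Cutting $E$ along $\gamma$ gives a four-holed sphere $R$. We regard its holes as punctures. Pushing the puncture $D$ then identifies $\pi_1(\CC\setminus\{0,1\})$ with the pure mapping class group $\PMod(R)$, and we view $N$ as a subgroup of $\PMod(R)$.

\begin{lemma}\label{mono}
\begin{enumerate}
\item For large $\ell$, the monodromy of $j(b_0,\ell,\ell)$ is a multitwist in which $\gamma$, $\delta$ and, if it is essential, $\delta_1$ have non-zero exponents.
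\item For $\alpha\in N$, the monodromy of $j(b_\alpha,0,0)$ preserves the oriented curves $\gamma$, $\delta$, $\delta_1$, and it induces $\alpha$ on $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cut the fibres along the multicurve $\sigma$ formed by the cores of all the gluing annuli. One piece is $C_x$ minus small disks about its special points. The other pieces come from $M$ and from the surgeries, and they form trivial bundles. The bundle of curves $C_x$, punctured at the special points, is defined over all of $Y$. Hence the monodromy of a loop in $X$ on the cut surface can be computed from any homotopic loop in $Y$, such as the loops given by (\ref{cable}). The action on the cut surface determines the monodromy on $\Sigma$ up to twists about the curves of $\sigma$ \cite[Proposition 3.20]{FM}.

On the punctured curve $C_{x^0}$, the full twist $b_0$ acts as $T_\delta^{\pm1}$ if $k=3$. If $k=4$, it acts as the product of $T_\delta^{\pm1}$ and the corresponding twist in the other sheet. The two lifts of $\partial D$ bound a subsurface of genus one, so they are not isotopic. The loops in $\theta_1$ and $\theta_2$ act as $T_\gamma^{\pm1}$ and $T_{\delta_1}^{\pm1}$, again together with the corresponding twists in the other sheet. This proves (1).

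The loop $b_\alpha$ carries the disk $D$ along $\alpha$ and fixes $0$, $1$ and $\infty$. If $k=4$, it preserves each sheet, because it fixes the two points over $1$. This proves (2).
\end{proof}

\section{Infinitely generated centralizers}

In this section we prove Theorems \ref{B} and \ref{C}. Both follow from the two lemmas below.

\begin{proof}[Proof of Theorem \ref{C}]
By Lemma \ref{cover}, the component $\cC$ contains a model family. Now apply Lemma \ref{central}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The implications $(1)\Rightarrow(2)\Rightarrow(3)\Rightarrow(4)$ were explained at the end of Section 1. Theorem \ref{C}, with $Q=G_0$, gives $(4)\Rightarrow(1)$.
\end{proof}

\begin{lemma}\label{central}
The conclusion of Theorem \ref{C} holds for every component $\cC$ that contains a model family.
\end{lemma}

\begin{proof}
Let $\rho:Q\to\Mod_{g,n}$ be the homomorphism induced by the monodromy. Take $\ell$ as in Lemma \ref{mono}. Choose a positive power of $j(b_0,\ell,\ell)$ that lies in $G_0$, and let $q$ be its image in $Q$.

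A mapping class that commutes with a multitwist permutes its curves. Hence the centralizer of $q$ has a finite-index subgroup $H$ consisting of those elements whose monodromy preserves the oriented curves $\gamma$, $\delta$ and $\delta_1$. Restriction to $R$ gives a homomorphism
$$\rho_R:H\to\PMod(R).$$
We show that its image is a finite-index subgroup of $N$, and so is free of infinite rank.

Let $N_0$ be the finite-index subgroup of $N$ formed by the $\alpha$ with $j(b_\alpha,0,0)\in G_0$. By Lemma \ref{commute}, these elements commute with $j(b_0,\ell,\ell)$ in $\po(\cC)$. By Lemma \ref{mono}, their images in $Q$ lie in $H$, and $\rho_R(H)\supset N_0$.

It remains to show that $\rho_R(H)\subset N$. The group $\PMod(R)$ is freely generated by twists $T_{\nu}$ and $T_{\nu'}$, where $\nu$ encloses $D$ and $0$, and $\nu'$ encloses $D$ and $1$. The subgroup $N$ consists of the words with exponent sum zero in $T_\nu$.

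Along $\gamma$ the flat form is a constant multiple of $dz/z$, so $\wn(\gamma)=0$. The curve $\nu$ encloses the origin, the $k$ poles of $f_{x^0}$, and no zero of $f_{x^0}$. Hence $\wn(\nu)=\pm6$ if $k=3$, and $\wn(\nu)=\pm2$ if $k=4$.

Let $\beta\subset E$ be any simple closed curve with $\langle\beta,\gamma\rangle=1$. Modulo the boundary of $E$, the curve $\nu'$ is null-homologous and $\nu$, suitably oriented, is homologous to $\gamma$. So $\langle\beta,\nu'\rangle=0$ and $\langle\beta,\nu\rangle=1$. By (\ref{twist}), the twist $T_\nu$ changes $\wn(\beta)$ by $\wn(\nu)$, while the twists about $\nu'$, $\gamma$, $\delta$ and $\delta_1$ do not change it. All these twists preserve the condition $\langle\beta,\gamma\rangle=1$.

Now let $f\in H$, and let $e$ be the exponent sum of $T_\nu$ in $\rho_R(f)$. On $E$, the class $\rho(f)$ agrees with the word $\rho_R(f)$ up to twists about $\gamma$, $\delta$ and $\delta_1$. Therefore
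$$\wn(\rho(f)\beta)=\wn(\beta)+e\wn(\nu).$$
The monodromy preserves winding numbers, so $e=0$ and $\rho_R(f)\in N$.
\end{proof}

\begin{lemma}\label{cover}
A component contains a model family if and only if it is not of Artin type.
\end{lemma}

\begin{proof}
If $\cC$ is of Artin type, then $\po(\cC)$ has a finite-index subgroup in which all centralizers of elements are finitely generated. By Lemma \ref{central}, such a component contains no model family. In particular, model families never lie in hyperelliptic components or in $\cH^{even}(6)$. The two families with trivial surgeries therefore lie in $\cH^{odd}(2,2)$ and $\cH^{odd}(6)$.

For the converse we use the classification of components. It suffices to produce a model family with the required orders of zeros and, where relevant, the required parity.

In genus $3$, the components to be reached are $\cH^{odd}(2,2)$, $\cH(2,1,1)$ and $\cH(1,1,1,1)$. We reach the last two by breaking up the zeros of the family in $\cH^{odd}(2,2)$.

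In genus $4$, we already have $\cH^{odd}(6)$. Breaking up its zero gives a model family in each stratum that has a zero of odd order. Bubbling a handle on the family in $\cH^{odd}(2,2)$ gives both components of $\cH(4,2)$. Breaking up the new zero then gives both components of $\cH(2,2,2)$.

In genus $g\geq5$, bubble $g-4$ handles on the family in $\cH^{odd}(6)$. This gives families in $\cH(2g-2)$ of either parity. Breaking up the zero gives every stratum, with either parity when all orders are even.
\end{proof}

\section{Commensurability with mapping class groups}

We now deduce Theorem \ref{A}. The three components of type $E$ need a separate argument, given in Lemma \ref{Etype}.

\begin{proof}[Proof of Theorem \ref{A}]
The group $A(A_m)$ is the braid group $\Mod_{0,m+1}^1$, and $A(A_m)_\Delta$ has finite index in $\Mod_{0,m+2}$. So (1) implies (2) and (4), by Theorem \ref{artin} and the remark after it. Capping the boundary components shows that (2) implies (3).

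Suppose that (4) holds. By quasi-isometric rigidity \cite{BKMM}, a finite-index subgroup of $\po(\PP\cC)$ maps with finite kernel onto a finite-index subgroup of some $\Mod_{h,p}$. In the cases of low complexity, the same conclusion follows from the quasi-isometric rigidity of virtually free groups. Passing to the centralizer of the finite kernel gives (3) for $\po(\PP\cC)$.

It remains to show that (3), for either choice of $G$, implies (1). Let $G_0\leq G$ be a finite-index subgroup with a central subgroup $Z$ such that $G_0/Z$ has finite index in $\Mod_{h,p}$. These properties persist when we shrink $G_0$. Mapping class groups are virtually torsion-free, so we may assume that $G_0/Z$ and the monodromy image of $G_0$ are torsion-free.

The component $\cC$ contains a square-tiled surface, and the monodromy group contains the affine group of that surface. Hence the monodromy image of $G_0$ contains two independent pseudo-Anosov classes. Their common centralizer is finite, so $Z$ has trivial monodromy. Thus $G_0/Z$ is a group $Q$ as in Theorem \ref{C}; if $G=\po(\PP\cC)$, we first take preimages in $\po(\cC)$. On the other hand, $\Mod_{h,p}$ is semihyperbolic \cite{DMS,HHP}, so every element of $G_0/Z$ has a finitely generated centralizer. By Theorem \ref{C}, the component $\cC$ is of Artin type.

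Suppose that its diagram is $E_m$. After shrinking again, $G_0$ is $\Lambda$ or $\ZZ\times\Lambda$, where $\Lambda$ is a torsion-free finite-index subgroup of $A(E_m)_\Delta$. The latter group is acylindrically hyperbolic \cite{CW}, so $\Lambda$ has trivial center. A torsion-free finite-index subgroup of $\Mod_{h,p}$ also has trivial center. Therefore $Z$ is the whole center of $G_0$, and $\Lambda\cong G_0/Z$. This contradicts Lemma \ref{Etype}. So $\cC$ is hyperelliptic.
\end{proof}

\begin{lemma}\label{Etype}
For $m=6,7,8$, the group $A(E_m)_\Delta$ is not commensurable with any $\Mod_{h,p}$.
\end{lemma}

\begin{proof}
The projectivized arrangement complement of type $E_m$ is an affine variety of dimension $m-1$, and it is aspherical \cite{De}. So $A(E_m)_\Delta$ has virtual cohomological dimension at most $m-1$. The centers of a maximal chain of irreducible standard parabolic subgroups generate a copy of $\ZZ^m$ in $A(E_m)$. Hence $A(E_m)_\Delta$ contains $\ZZ^{m-1}$. Its virtual cohomological dimension and the maximal rank of its abelian subgroups are therefore both $m-1\geq5$.

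Suppose that it is commensurable with $\Mod_{h,p}$. The maximal rank of an abelian subgroup of $\Mod_{h,p}$ is $3h-3+p$ \cite{BLM}. For $h\geq2$, the virtual cohomological dimension is $4h-4+p$ if $p>0$ and $4h-5$ if $p=0$ \cite{Ha}. These numbers agree only for $(h,p)=(2,0)$, where they equal $3$. So $(h,p)$ is $(0,m+2)$ or $(1,m-1)$.

In the first case $A(E_m)_\Delta$ is commensurable with $A(A_m)_\Delta$. Taking products with $\ZZ$, we find that $A(E_m)$ is commensurable with $A(A_m)$. Cumplido--Paris proved that this is false \cite{CP}.

In the second case we use a theorem of Korkmaz \cite{Ko}. For $p\geq3$, every isomorphism between finite-index subgroups of $\Mod_{1,p}$ is conjugation by a unique element of the extended mapping class group $\Mod^\pm_{1,p}$. Choose a finite-index normal subgroup of $A(E_m)_\Delta$ that is identified with a finite-index subgroup of $\Mod_{1,p}$. The conjugation action on it gives a homomorphism $A(E_m)\to\Mod^\pm_{1,p}$ whose image has finite index. Forgetting the marked points, we get a homomorphism to $\operatorname{GL}_2(\ZZ)$ whose image has finite index.

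Let $L\cong F_2\times\ZZ/2$ be the level $2$ subgroup of $\operatorname{SL}_2(\ZZ)$. The group $\operatorname{GL}_2(\ZZ)/[L,L]$ is solvable and virtually $\ZZ^2$. So $A(E_m)$ has a non-cyclic solvable quotient. However, the commutator subgroup of $A(A_4)$ is perfect \cite{GL}. In a solvable quotient of $A(E_m)$, the four standard generators of any $A_4$ subdiagram therefore have the same image. Every edge of $E_m$ lies in such a subdiagram, so the quotient is cyclic. This is a contradiction.
\end{proof}

\textbf{Quadratic differentials.} The family of genus $4$ also applies to strata of quadratic differentials that have at most simple poles and are not squares of $1$-forms.

\begin{theorem}\label{quad}
The equivalences of Theorem \ref{A} hold for every component of such a stratum in genus $g\geq5$.
\end{theorem}

\begin{proof}
By \cite{La}, a stratum $\mathcal{Q}(k_1,\dots,k_n)$ of genus $g\geq5$ has exactly one non-hyperelliptic component. Hyperelliptic components are, up to finite orbifold covers, $\CC^*$-bundles over moduli spaces of pointed spheres. They satisfy (2)--(4) as before.

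In positive genus, the residue map of a primitive meromorphic quadratic stratum is surjective, apart from exceptions in genus one whose poles of order greater than $1$ all have order $2$ or $4$ \cite{GT}. So there is a non-square quadratic differential of genus $g-4$ with singularities of orders $k_1,\dots,k_n$ and one further pole, of order $16$ and with zero residue. Near that pole it equals $(d(v^7))^2$ for a coordinate $v$ tending to infinity. Insert this surface at the zero of the squares of our forms in $\cH^{odd}(6)$, by the gluing $u=\lambda v$.

Lemmas \ref{mono} and \ref{central} hold for the resulting family with the same proofs, winding numbers now being measured against the horizontal line field. The component containing the family thus satisfies the conclusion of Theorem \ref{C}, and so it is the non-hyperelliptic one. The proof of Theorem \ref{A} shows that it satisfies none of (2)--(4).
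\end{proof}

\section{Finiteness properties of framed mapping class groups}

In this section we prove Theorem \ref{D}. We use the following elementary fact. If a group $F$ is of type $FP_m$, then every class in $H^m(F;\bigoplus_j M_j)$ has only finitely many non-zero components. Indeed, such a class is represented by a homomorphism defined on a finitely generated module.

\begin{proof}[Proof of Theorem \ref{D}]
Put $m=3h-3+p$. Let $F$ be a torsion-free finite-index subgroup of the framed mapping class group. It acts freely on the Teichm\"uller space $\mathcal{T}\cong\RR^{2m}$. It suffices to show that $F$ is not of type $FP_m$.

\textit{Pants decompositions.} Every one-holed torus contains a non-separating curve with winding number zero. To find one, apply the Euclidean algorithm and (\ref{twist}) to two curves that meet once. Fix such a curve $\gamma$ and a curve $\beta$ meeting it once.

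Since $h\geq2$, there is a curve $\nu$ that is disjoint from $\gamma$, meets $\beta$ once, and together with $\gamma$ bounds an unpunctured subsurface of genus one. By the Poincar\'e--Hopf theorem, $\wn(\nu)=\pm2$. The curves $\beta_j=T_\nu^j\beta$ meet $\gamma$ once, and $|\wn(\beta_j)|\to\infty$.

For each $j$, extend the regular neighborhood of $\gamma\cup\beta_j$ to a system of $h$ disjoint one-holed tori. Choose a non-separating curve with winding number zero in each of them, taking $\gamma$ in the first. The complement of the tori is planar, so these curves extend to a pants decomposition $\mathcal{P}_j$ whose other curves are all separating. By (\ref{twist}), every twist about a curve of $\mathcal{P}_j$ preserves the framing. The group generated by these twists therefore meets $F$ in a subgroup $V_j\cong\ZZ^m$.

\textit{Fixed loci of reflections.} Choose seams in the pants of $\mathcal{P}_j$ that match across the pants curves, in such a way that the seam joining the two sides of $\gamma$ closes up to $\beta_j$. The reflections in the seams combine to an orientation-reversing involution $\iota_j$ that fixes $\beta_j$ pointwise. In the associated Fenchel--Nielsen coordinates, $\iota_j$ preserves the lengths and negates the twists. So its fixed locus $Z_j\subset\mathcal{T}$ is the closed submanifold of codimension $m$ on which all twists vanish.

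The mapping class of $\iota_j$ determines the isotopy classes of its finitely many fixed closed curves. The absolute values of their winding numbers are invariant under conjugation by $F$. Hence the $\iota_j$ fall into infinitely many $F$-conjugacy classes. The extended mapping class group acts properly discontinuously on $\mathcal{T}$, so only finitely many of its elements have a fixed point in a given compact set. After passing to a subsequence, the $F$-orbits $\mathcal{Z}_j$ of the submanifolds $Z_j$ are therefore distinct, and $\bigcup_j\mathcal{Z}_j$ is a locally finite collection.

\textit{The cohomology class.} We compute the cohomology of $F$ with those smooth singular simplices in $\mathcal{T}$ whose faces are all transverse to the members of this collection. Counting modulo $2$ the intersections of an $m$-simplex with each member gives an equivariant cocycle. By local finiteness, it takes values in a direct sum. It thus defines a class
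$$\tau=(\tau_j)_j\in H^m\Big(F;\bigoplus_j\FF_2[\mathcal{Z}_j]\Big).$$

We claim that every $\tau_j$ is non-zero. Restrict $\tau_j$ to $V_j$, and apply the $V_j$-invariant map $\FF_2[\mathcal{Z}_j]\to\FF_2$ that sums the coefficients over the $V_j$-orbit of $Z_j$. Let $\Pi\cong\RR^m$ be the subset of $\mathcal{T}$ where all the curves of $\mathcal{P}_j$ have length $1$. The group $V_j$ acts on $\Pi$ as a lattice of translations. It permutes the $V_j$-translates of $Z_j$ freely and transitively, and each of them meets $\Pi$ transversely in exactly one point. The resulting class in $H^m(V_j;\FF_2)$ therefore evaluates to $1$ on the torus $\Pi/V_j$.

So $\tau$ has infinitely many non-zero components, and $F$ is not of type $FP_m$.
\end{proof}

\begin{thebibliography}{99}
\footnotesize

\bibitem{AB} J.~M. Alonso and M.~R. Bridson, \textit{Semihyperbolic groups}, Proc. London Math. Soc. 70 (1995).

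\bibitem{BKMM} J. Behrstock, B. Kleiner, Y. Minsky and L. Mosher, \textit{Geometry and rigidity of mapping class groups}, Geom. Topol. 16 (2012).

\bibitem{BB} M. Bestvina and N. Brady, \textit{Morse theory and finiteness properties of groups}, Invent. Math. 129 (1997).

\bibitem{BLM} J. Birman, A. Lubotzky and J. McCarthy, \textit{Abelian and solvable subgroups of the mapping class groups}, Duke Math. J. 50 (1983).

\bibitem{CR} A. Calderon and J. Russell, \textit{Hierarchical hyperbolicity of admissible curve graphs and the boundary of marked strata}, arXiv:2409.06798.

\bibitem{CS} A. Calderon and N. Salter, \textit{Framed mapping class groups and the monodromy of strata of abelian differentials}, J. Eur. Math. Soc. 25 (2023).

\bibitem{CW} M. Calvez and B. Wiest, \textit{Acylindrical hyperbolicity and Artin--Tits groups of spherical type}, Geom. Dedicata 191 (2017).

\bibitem{Ch} R. Charney, \textit{Artin groups of finite type are biautomatic}, Math. Ann. 292 (1992).

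\bibitem{CHQY} D. Chen, J. Huang, Y. Qiu and F. Yu, \textit{Non-asphericity of strata of Abelian differentials: fundamental groups and Smith theory}, arXiv:2612.02401.

\bibitem{CP} M. Cumplido and L. Paris, \textit{Commensurability in Artin groups of spherical type}, Rev. Mat. Iberoam. 38 (2022).

\bibitem{De} P. Deligne, \textit{Les immeubles des groupes de tresses g\'en\'eralis\'es}, Invent. Math. 17 (1972).

\bibitem{DPS} A. Dimca, \c{S}. Papadima and A. Suciu, \textit{Non-finiteness properties of fundamental groups of smooth projective varieties}, J. Reine Angew. Math. 629 (2009).

\bibitem{DMS} M. Durham, Y. Minsky and A. Sisto, \textit{Stable cubulations, bicombings, and barycenters in mapping class groups}, Geom. Topol. 27 (2023).

\bibitem{FM} B. Farb and D. Margalit, \textit{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{GT} Q. Gendron and G. Tahar, \textit{Quadratic differentials with prescribed singularities}, arXiv:2111.12653.

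\bibitem{Gi1} R. Giannini, \textit{Monodromy kernels for strata of translation surfaces}, arXiv:2307.12901.

\bibitem{Gi2} R. Giannini, \textit{About the even minimal stratum of translation surfaces in genus 4}, arXiv:2412.13936.

\bibitem{GL} E.~A. Gorin and V.~Ya. Lin, \textit{Algebraic equations with continuous coefficients and some problems of the algebraic theory of braids}, Mat. Sb. 78 (1969).

\bibitem{HHP} T. Haettel, N. Hoda and H. Petyt, \textit{Coarse injectivity, hierarchical hyperbolicity and semihyperbolicity}, Geom. Topol. 27 (2023).

\bibitem{Ha} J. Harer, \textit{The virtual cohomological dimension of the mapping class group of an orientable surface}, Invent. Math. 84 (1986).

\bibitem{HJ} S. Humphries and D. Johnson, \textit{A generalization of winding number functions on surfaces}, Proc. London Math. Soc. 58 (1989).

\bibitem{KZ97} M. Kontsevich and A. Zorich, \textit{Lyapunov exponents and Hodge theory}, arXiv:hep-th/9701164.

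\bibitem{KZ03} M. Kontsevich and A. Zorich, \textit{Connected components of the moduli spaces of Abelian differentials with prescribed singularities}, Invent. Math. 153 (2003).

\bibitem{Ko} M. Korkmaz, \textit{Automorphisms of complexes of curves on punctured spheres and on punctured tori}, Topology Appl. 95 (1999).

\bibitem{La} E. Lanneau, \textit{Connected components of the strata of the moduli spaces of quadratic differentials}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).

\bibitem{LM} E. Looijenga and G. Mondello, \textit{The fine structure of the moduli space of abelian differentials in genus 3}, Geom. Dedicata 169 (2014).

\bibitem{MR} J. Millson and M.~S. Raghunathan, \textit{Geometric construction of cohomology for arithmetic groups I}, Proc. Indian Acad. Sci. Math. Sci. 90 (1981).

\bibitem{Sa} N. Salter, \textit{Fundamental groups of strata of abelian differentials of low codimension}, arXiv:2509.25357.

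\bibitem{Sh} I. Shimada, \textit{Generalized Zariski--van Kampen theorem and its application to Grassmannian dual varieties}, Internat. J. Math. 21 (2010).

\end{thebibliography}

\end{document}
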